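\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bt}{\mathbf t}
\newcommand{\bH}{\mathbf H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cR}{\mathcal R}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\baselineskip=15.5pt

\title[Density of monodromies of differential systems]{The monodromy map for
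differential systems has dense image}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a connected complex semisimple group. We prove that every topologically trivial
representation in $G$ of the fundamental group of a closed oriented surface of genus $g\geq 3$
is a limit of monodromies of holomorphic connections on the trivial principal $G$-bundle, the
complex structure being allowed to vary. This holds although these monodromies form a set of
measure zero as soon as $\dim G>3$. We prove the same density theorem for logarithmic
connections with $d\geq 4$ poles, in every genus $g\geq 1$. In the logarithmic case we deduce that
an open dense set of representations is realized on the trivial bundle if and only if
$g\dim G\leq 3g-3+d$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Hilbert's twenty-first problem asks which representations of the fundamental group of a
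punctured sphere come from logarithmic connections on the trivial bundle. In positive genus
most flat bundles are not holomorphically trivial. The question then is to describe the
representations that arise on the trivial bundle when the complex structure is allowed to move
(see \cite{Ka}, \cite{Gh}, \cite{CDHL}).

We first fix the setting and recall what is known. Let $G$ be a connected complex semisimple
group with Lie algebra $\g$. Let $S_0$ be a closed oriented surface of genus $g$, and let
$D_0\subset S_0$ consist of $d\geq 0$ points. A \emph{$\g$--differential system} is a point
$(X,D)$ of the Teichm\"uller space of $(S_0,D_0)$ together with a connection $\dd+A$ on
$X\times G$, where $A\in H^0(X,K_X(D))\otimes\g$. Its monodromy is a representation
$\pi_1(S_0\setminus D_0)\to G$. This representation is \emph{topologically trivial}, meaning that it
lifts to the simply connected cover of $G$; the condition is empty if $d>0$. A system is
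\emph{irreducible} if its monodromy lies in no proper parabolic subgroup.

The differential of the monodromy map was studied in \cite{CDHL}, \cite{BD}, \cite{MT} for
$d=0$, and in \cite{ABDH} for $d>0$. The global results on its image that we know of concern
${\rm SL}(2,\C)$. Systems with Fuchsian monodromy were constructed in \cite{BDHH1}, and systems
with monodromy in a cocompact lattice in \cite{BDHH2}. Lin and Markovi\'c \cite{LM} then proved
that every discrete faithful representation of a closed surface group in ${\rm SL}(2,\C)$
occurs. For that group the space of systems and the character variety have the same dimension,
and \cite{LM} uses a continuity method. For a general $G$ and $d=0$, the dimension of the space of systems
falls short by $(g-1)(\dim G-3)$. In higher rank a general representation is therefore not a
monodromy, and the question becomes where the monodromies lie.

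We show that they accumulate everywhere (see Theorem \ref{main}).

\begin{theorem}\label{thm-i}
Assume that one of the following holds:
\begin{enumerate}
\item $g\geq 3$ and $d=0$;
\item $g\geq 1$ and $d\geq 4$.
\end{enumerate}
Then the monodromies of irreducible $\g$--differential systems are dense, for the analytic
topology, in the space of topologically trivial representations
$\pi_1(S_0\setminus D_0)\to G$.
\end{theorem}

So no open condition on a representation, other than its topological type, prevents it from being
a monodromy. For example, when $g\geq3$ the monodromies of holomorphic $\mathfrak{sl}_n$--systems are dense
in the set of Anosov representations in ${\rm SL}(n,\C)$, and they also approach every unitary representation.

With enough poles, approximation becomes exact realization. This gives a form of Hilbert's
twenty-first problem in every genus, with a sharp bound (see Theorem \ref{main2}).

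\begin{theorem}\label{thm-ii}
Assume that $g\geq 1$ and $d\geq 4$. If $g\dim G\leq 3g-3+d$, then the image of the monodromy map
contains an open dense subset of the character variety. If $g\dim G>3g-3+d$, then the image is dense
and has measure zero.
\end{theorem}

Density fails for $d=1$ and $d=2$, because the residue theorem constrains the local monodromies.
The cases $d=3$ and $(g,d)=(2,0)$ are not settled here. Theorem \ref{thm-i} also does not decide
whether an individual representation, such as one with values in a lattice, is a monodromy.

The proof starts by cutting $S_0$ open to a punctured sphere. There we approximate the given
representation by the monodromy of a Fuchsian system with very large residues, which are
opposite at the punctures to be reglued. Such a system is close to $NA$, with $N$ large and $A$ a
Higgs field. Its monodromy can stay bounded if all periods of the cameral curve of $A$ are
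imaginary; this is the classical Boutroux condition. If the periods are also independent over
$\mathbb Q$, then the phases equidistribute as $N$ grows, and this makes up for the missing
dimensions.

The main point is to find such a cameral curve which comes from a Higgs field on the
\emph{trivial} bundle over a nodal curve. Existence theorems for Boutroux curves are known (see
\cite{EO}), but we need a curve that is smooth and in general position. We obtain it by smoothing a real
nodal curve, and we prove general position with Ax's theorem. The asymptotic analysis uses the
non-abelianization of Gaiotto, Moore and Neitzke \cite{GMN}, extended to reductive groups in
\cite{IM} (see also \cite{Ku}, \cite{CN}), and the gluing of local models familiar from the
method of Deift and Zhou \cite{DZ}. We prove the versions that we need.

In Section \ref{s2} we show that the Hitchin map is dominant on the trivial bundle. Section
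\ref{s3} constructs the cameral curves, and Section \ref{s4} the Fuchsian systems. The two
theorems are proved in Section \ref{s5}.

\section{Higgs fields on the trivial bundle}\label{s2}

It suffices to prove Theorem \ref{thm-i} for simply connected $G$, and we assume this until
Theorem \ref{main2}. Let $T$ be a maximal torus, of dimension $\ell$, with Lie algebra $\ft$,
normalizer $\mathcal N$ and Weyl group $W$. Let $\Delta^+$ be a set of positive roots,
$\Lambda$ the coroot lattice, and $\ft_\R=\Lambda\otimes\R$. Real and imaginary parts in $\ft$
refer to $\ft_\R$. The centralizer of a regular element of $T$ is $T$. Let $P_1,\dots,P_\ell$ be
basic invariant polynomials on $\g$, of degrees $m_i+1$.

Fix $h\geq 3$. Let $t=(p_1,q_1,\dots,p_h,q_h)$ be distinct points of $\C\subset\PP$, let
$D_t$ be their sum, and put $L=K_{\PP}(D_t)$. Let $C_t$ be the nodal curve obtained by identifying
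$p_j$ with $q_j$ for all $j$, and let $K$ be its dualizing sheaf. The forms
$$
\psi_j=\frac{\dd z}{z-p_j}-\frac{\dd z}{z-q_j}
$$
are a basis of $H^0(K)\subset H^0(\PP,L)$. For $A\in H^0(\PP,L)\otimes\g$ put
$\cH(A)=(P_i(A))_i$. This restricts to the Hitchin map
\begin{equation}\label{hit}
\cH\,:\,H^0(K)\otimes\g\,\longrightarrow\,\cB_t:=\bigoplus\nolimits_i H^0(C_t,K^{m_i+1}).
\end{equation}
Let $\cB$ be the total space of the vector bundle with fibers $\cB_t$.

\begin{proposition}\label{dom}
There is a proper Zariski closed subset $\mathcal E\subset\cB$ such that every
$u\in\cB_t\setminus\mathcal E$ is of the form $\cH(A)$, where $A\in H^0(K)\otimes\g$ satisfies:
\begin{enumerate}
\item the differential of \eqref{hit} at $A$ is surjective;
\item the residues of $A$ at $p_{h-1}$ and $p_h$ generate $\g$.
\end{enumerate}
\end{proposition}

For $\mathfrak{sl}_2$ and smooth curves, (1) is the multiplication theorem \cite[Theorem 1.1]{Gi}
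used in \cite{BD}, \cite{ABDH} and \cite{LM}. The proof of \eqref{k2} below is an argument of
Petri's type for that theorem.

\begin{proof}
Both conditions are Zariski open in $(t,A)$, and a general pair of elements generates $\g$. By
Chevalley's theorem it suffices to find one pair $(t,A)$ satisfying (1).

For general $t$ the canonical map of $C_t$ is birational. Otherwise it would be a double cover of a
rational normal curve, and an involution of $\PP$ would exchange $p_j$ and $q_j$ for all $j$. By the general position
theorem \cite[Ch.~III, \S1]{ACGH}, a general $x\in H^0(K)$ vanishes on a set $Z$ of $2h-2$ smooth points, any
$h-1$ of which impose independent conditions on $H^0(K)$. The space $U=H^0(K)|_Z$ has dimension
$h-1$. By the residue theorem, $H^0(K^2)|_Z$ is a hyperplane whose equation involves every point of
$Z$. For $n\geq 3$ the restriction of $H^0(K^n)$ to $Z$ is surjective.

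Choose $y,w\in H^0(K)$, nonzero in $U$, that vanish on disjoint subsets of $Z$ with $h-2$ points each.
Then $yU$ and $wU$ have dimension $h-1$. Their intersection is supported at two points and lies in
the hyperplane, so it has dimension at most one. Hence
\begin{equation}\label{k2}
H^0(K^2)=(x,y,w)\,H^0(K).
\end{equation}
This remains true for general $y$ and $w$, so we may suppose that $y$ has no zero on $Z$.

Now $(x,y)H^0(K^2)$ is a hyperplane of $H^0(K^3)$. If it contained all cubes, it would contain
$H^0(K)H^0(K^2)$, by polarization and \eqref{k2}. Multiplication by each function $y'/y$, $y'\in U$, would then preserve
$H^0(K^2)|_Z$. So these functions would be constant on $Z$, contradicting $\dim U\geq 2$.
We may therefore suppose that $w^3\notin(x,y)H^0(K^2)$. Also $H^0(K^n)=(x,y)H^0(K^{n-1})$ for $n\geq 4$. If $S^j$
denotes the forms of degree $j$ in $x,y$, with $S^{-1}=0$, we obtain
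\begin{equation}\label{km}
H^0(K^{m+1})=(S^m+wS^{m-1})H^0(K)+w^3S^{m-2},\qquad m\geq 1.
\end{equation}

Let $Y^\epsilon_m$ be the space of forms of degree $m$ in $x,y,w$ that are annihilated by
$\partial_w^2-\epsilon\,\partial_x\partial_y$. For $f\in S^m$ and $f'\in S^{m-1}$ it contains elements
$$
E(f)=f+\tfrac{\epsilon}{2}w^2f_{xy}+O(\epsilon^2),\qquad
E'(f')=wf'+\tfrac{\epsilon}{6}w^3f'_{xy}+O(\epsilon^2).
$$
By Euler's identity,
$$
m\,wE(f)-xE'(f_x)-yE'(f_y)=\tfrac{m+1}{3}\,\epsilon\, w^3f_{xy}+O(\epsilon^2).
$$
So every element of the right side of \eqref{km} is a limit of elements of $Y^\epsilon_mH^0(K)$
as $\epsilon\to0$. Hence, for small $\epsilon\neq0$,
\begin{equation}\label{harm}
Y^\epsilon_{m_i}H^0(K)=H^0(K^{m_i+1})\qquad\text{for all } i.
\end{equation}

Let $\mathfrak s\subset\g$ be a principal $\mathfrak{sl}_2$. Choose linear coordinates on $\mathfrak s$ in which the
invariant Laplacian is $\partial_w^2-\epsilon\,\partial_x\partial_y$, and let $A\in H^0(K)\otimes\mathfrak s$ have
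coordinates $x,y,w$. As an $\mathfrak s$--module, $\g=\bigoplus\g_j$ with $\g_j$ irreducible of dimension
$2m_j+1$ \cite{Ko1}. By equivariance, for $a\in\mathfrak s$ and $b\in\g_j$,
$$
\dd P_i(a)(b)=c_{ij}\,\kappa(a)^{(m_i-m_j)/2}\,y_b(a).
$$
Here $\kappa$ is the invariant quadratic form, $b\mapsto y_b$ is an isomorphism
$\g_j\to Y^\epsilon_{m_j}$, and $c_{ij}=0$ unless $m_i-m_j$ is even and nonnegative. The $\dd P_i$
are independent at a regular nilpotent element \cite{Ko2}. So the diagonal blocks $m_i=m_j$ of the
block triangular matrix $(c_{ij})$ are invertible, and (1) follows from \eqref{harm}.
\end{proof}

\section{Cameral curves with imaginary periods}\label{s3}

\subsection{Admissible points}

For $k=(k_1,\dots,k_h)\in\ft^h$ with regular entries, put $\omega=\sum k_j\psi_j$. Let
$\cB_{t,k}\subset\cB_t$ be the affine space of sections that agree with $\cH(\omega)$ at the nodes.
Since $\sum m_i=|\Delta^+|$,
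\begin{equation}\label{dimb}
\dim\cB_{t,k}=(2h-2)|\Delta^+|-\ell .
\end{equation}
The triples $(t,k,u)$ with $u\in\cB_{t,k}$ form a manifold \'etale over $\cB$.

The \emph{cameral curve} $\Sigma$ of $u$ is the inverse image of $u$ under
$\ft\otimes L\to\bigoplus L^{m_i+1}$. It is a $W$--cover of $\PP$, and it carries a tautological
equivariant $\ft$--valued form $\lambda$. Above $p_j$ and $q_j$ we mark the points where $\lambda$ has
residue $k_j$ and $-k_j$ respectively. Let $\Sigma^\circ$ be the part of $\Sigma$ above
$\PP\setminus D_t$. When $\Sigma$ is smooth and connected, put
$$
\bH=H^1(\Sigma^\circ,\ft)^W,\qquad \bH_0=H^1(\Sigma,\ft)^W .
$$
The residues at the marked points give a map $\Res:\bH\to\ft^{2h}$ with kernel $\bH_0$. It is onto because
$\ft^W=0$. Let $\bH'\subset\bH$ consist of the classes with opposite residues at $p_j$ and $q_j$ for all
$j$. These spaces are defined over $\mathbb Q$.

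We call $(t,k,u)$ \emph{admissible} if the following hold:
\begin{enumerate}
\item[(A1)] the discriminant of $u$ has simple zeros, and $\Sigma$ is connected;
\item[(A2)] $\re\lambda=\dd f$ for an equivariant function $f:\Sigma^\circ\to\ft_\R$;
\item[(A3)] the class $[\lambda]$ lies in no rational hyperplane of $\bH'$;
\item[(A4)] $u\notin\mathcal E$.
\end{enumerate}
Let $\mathcal K$ be the set of $k\in\ft_\R^h$ such that $\alpha(k_1)<0<\alpha(k_j)$ for all
$\alpha\in\Delta^+$ and $j\geq2$.

\begin{proposition}\label{adm}
Let $O\subset\mathcal K$ be open and nonempty. There is a real analytic family of triples
$(t,k,u)$ satisfying {\rm (A1)} and {\rm (A2)}, parametrized by a contractible manifold $M$, such that
$k$ is an open map $M\to O$ and the admissible points are dense in $M$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{A real nodal curve}

Choose $k^*\in O$ such that, for each $j\geq2$, the numbers
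$\varpi_{\alpha,j}=|\alpha(k^*_j)/\alpha(k^*_1)|$, $\alpha\in\Delta^+$, are distinct. Choose distinct real
numbers $c_2,\dots,c_h$ such that none of the $b_j=1/(1+c_j^2)$ equals their mean $\overline b$.
Let $\mathcal S$ be the connected manifold of pairs $(t,k)$ such that $q_j=\overline{p_j}$ for all $j$,
$k$ is real and near $k^*$, $p_1$ is near $i$, and, for $j\geq2$, $\re p_j$ is near $c_j$ and
$\epsilon_j=\im p_j$ is small and positive.

On the real line,
$$
\alpha(\omega)=2i\sum\nolimits_j\frac{\alpha(k_j)\im p_j}{|x-p_j|^2}\,\dd x .
$$
So for $(t,k)\in\mathcal S$ and $j\geq2$, the form $\alpha(\omega)$ has two real zeros $x_{\alpha,j,\pm}$ for which
\begin{equation}\label{zeros}
\epsilon_j^{-1/2}\,(x_{\alpha,j,\pm}-\re p_j)\quad\text{is close to}\quad\pm(\varpi_{\alpha,j}/b_j)^{1/2}.
\end{equation}
These account for all its $2h-2$ zeros. Let $I$ be the set of indices $a=(\alpha,j,\pm)$, and write
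$\alpha_a=\alpha$. The points $x_a$ are pairwise distinct. Put
$$
V=\Big\{\nu\in\R^I\ :\ \sum\nolimits_a\nu_a\alpha_a^\vee=0\Big\}.
$$
The subspace $\{(\alpha_a(e))_a: e\in\ft_\R\}$ is the orthogonal complement of $V$ for the weights
$1/(\alpha_a,\alpha_a)$. Let $\pr:\R^I\to V$ be the projection along it.

For $v\in\C^h$, let $t+v$ be obtained from $t$ by replacing $p_j$ with $p_j+v_j$. The numbers
$\re\int_\infty^{x_a}\alpha_a(\omega)$ vanish on $\mathcal S$. The projection of twice their derivative in the
direction $v$ is
\begin{equation}\label{delta}
\delta(v)=-2\pr\Big(\sum\nolimits_j\alpha_a(k_j)\re\frac{v_j}{x_a-p_j}\Big)_{a\in I}.
\end{equation}

\begin{lemma}\label{nonprop}
At some point $(t_0,k_0)\in\mathcal S$, the real linear forms $\delta_a$, $a\in I$, are pairwise
linearly independent.
\end{lemma}

\begin{proof}
Take $k=k^*$, $p_1=i$, $p_j=c_j+i\epsilon$, and $v=(is_1,\sqrt\epsilon s_2,\dots,\sqrt\epsilon s_h)$ with
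$s$ real. As $\epsilon\to0$, the entry of index $(\alpha,j,\pm)$ of the vector inside $\pr$ in \eqref{delta} tends to
$$
-\alpha(k_1)\,b_js_1\pm|b_j\,\alpha(k_1)\alpha(k_j)|^{1/2}s_j .
$$
The projection $\pr$ replaces $b_js_1$ by $(b_j-\overline b)s_1$ and leaves the second term unchanged. The limit
of $\delta_a$ therefore involves exactly $s_1$ and $s_j$. The ratio of the two coefficients is
$\pm\sqrt{\varpi_{\alpha,j}}$ times a nonzero number depending only on $j$.
\end{proof}

\subsection{Periods near the nodal curve}

Let $(t,k,u)$ be near $(t_0,k_0,\cH(\omega))$, and fix small disjoint discs around the points $x_a$.
Outside them, $u$ has a unique lift $\omega_u$ to a $\ft$--valued form close to $\omega$. This singles out a sheet of
$\Sigma$. On the disc of index $a$ we have $\omega_u=\zeta+\frac12\alpha_a^\vee\sqrt q$. Here $\zeta$ is
holomorphic with values in $\ker\alpha_a$, and $q$ is a holomorphic quadratic differential close to one
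with a double zero. In a coordinate $w$ depending holomorphically on the parameters,
$q=(w^2+2\nu_a)\dd w^2$ (see \cite{HM}). We choose $w$ so that $\sqrt q$ is close to $w\,\dd w$ on the boundary.
The period of $\omega_u$ around the disc is then $\pi i\nu_a\alpha_a^\vee$, so $\nu\in V\otimes\C$ by the residue theorem.

At $u=\cH(\omega)$, with $t$ and $k$ fixed, the first variation of $\omega_u$ has at most simple poles at the $x_a$ and no other poles. Hence it equals
\begin{equation}\label{var}
\sum\nolimits_b\frac{\dot\nu_b\,\alpha_b^\vee}{2}\,\frac{\dd z}{z-x_b}.
\end{equation}
By \eqref{dimb}, the map $\nu:\cB_{t,k}\to V\otimes\C$ is thus a local isomorphism, and we use $(t,k,\nu)$ as coordinates. If all $\nu_a$ are nonzero, then
(A1) holds; $\Sigma$ is connected because its monodromy contains every reflection.

Let $Q_a$ be the integral of $\alpha_a(\omega_u)$ along a chosen path from $\infty$ to a branch point in the disc of
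index $a$. The primitive of $\sqrt{w^2+2\nu}$ that vanishes at a branch point is
$$
\tfrac12w\sqrt{w^2+2\nu}+\nu\log\big(w+\sqrt{w^2+2\nu}\big)-\tfrac12\nu\log(-2\nu).
$$
Together with \eqref{var}, this gives
\begin{equation}\label{Q}
Q_a=\tfrac12\nu_a\log\nu_a+Z_a(t,k,\nu),\qquad
Z_a=\int_\infty^{x_a}\alpha_a(\omega)+\sum\nolimits_b\Gamma_{ab}\nu_b+O(\nu^2),
\end{equation}
with $Z_a$ holomorphic. If $\alpha_a(\omega)\sim\gamma_a(z-x_a)\dd z$ at $x_a$, then, up to additive constants,
\begin{equation}\label{Gamma}
\Gamma_{ab}=\tfrac12\alpha_a(\alpha_b^\vee)\log(x_a-x_b)\quad(a\neq b),\qquad
\Gamma_{aa}=-\tfrac12\log\gamma_a .
\end{equation}
(Split the integral at a point $z$, take the term linear in $\nu$, and let $z\to x_a$.)

\begin{lemma}\label{exact}
Suppose that all $\nu_a$ are nonzero. A closed equivariant $\ft$--valued form $\theta$ on $\Sigma^\circ$ is exact if and only if its periods
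around the poles and around the discs vanish, and there is $e\in\ft$ such that the integral of $\alpha_a(\theta)$ along the
path defining $Q_a$ equals $\alpha_a(e)$ for all $a$.
\end{lemma}

\begin{proof}
If those periods vanish, $\int_\infty\theta-e$ is single valued on the distinguished sheet. It extends
to the adjacent annulus above the disc of index $a$. The extension is equivariant for the reflection in $\alpha_a$
exactly when $\alpha_a$ kills its value at a ramification point. If this holds for all $a$, the $W$--translates glue to a
primitive on $\Sigma^\circ$. For the converse, use an equivariant primitive.
\end{proof}

Apply the lemma to $\re\lambda$. When $k$ and $\nu$ are real and all $\nu_a\neq0$, condition (A2) becomes
\begin{equation}\label{bout}
\pr\big(\nu_a\log|\nu_a|+2\re Z_a\big)_a=0 .
\end{equation}

\subsection{Construction of the family}

Choose $v_0$ with $\delta_a(v_0)\neq0$ for all $a$. Let $(t,k)\in\mathcal S$ and $v$ be near $(t_0,k_0)$ and
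$v_0$, and let $s,\tau$ be small real numbers. Consider the following equation for $n\in V$ near $\delta(v_0)$:
\begin{equation}\label{ift}
n=\pr\big(\tau\,n_a\log|n_a|+2s^{-1}\re Z_a(t+sv,\,k,\,s\tau n)\big)_a .
\end{equation}
The right side is real analytic, because $\re Z_a(t,k,0)=0$ on $\mathcal S$. For $s=\tau=0$ it equals
$\delta(v)$. So \eqref{ift} has a real analytic solution $n(t,k,v,s,\tau)$.

Let $M$ be a small box of parameters $(t,k,v,\tau)$ with $0<\tau<\tau_0$. To a point of $M$ we attach the triple with
coordinates
\begin{equation}\label{fam}
(t+sv,\ k,\ \nu=s\tau n),\qquad\text{where } s=\tau^{-1}e^{-1/\tau}.
\end{equation}
Then $\log|\nu_a|=-1/\tau+\log|n_a|$, so \eqref{ift} is equivalent to \eqref{bout}. Hence (A1) and (A2) hold on $M$.

We will use the following theorem of Ax \cite[Theorem 3]{Ax}. If germs of holomorphic functions $f_1,\dots,f_r$ are linearly
independent over $\mathbb Q$ modulo constants, then the field $\C(f_1,\dots,f_r,e^{f_1},\dots,e^{f_r})$ has transcendence degree at least
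$r$ plus the generic rank of $(\dd f_1,\dots,\dd f_r)$.

\begin{lemma}\label{zar}
Let $F$ be a real analytic function of $(t,k,\nu)\in\C^{2h}\times\ft_\R^h\times V$, defined on a connected
neighborhood of the closure of the family \eqref{fam}. If $F$ vanishes on the family, then $F=0$.
\end{lemma}

\begin{proof}
The function $F(t+sv,k,s\tau n)$ is analytic in the independent variables $s,\tau$ near the origin. It
vanishes on the curve $s=\tau^{-1}e^{-1/\tau}$, which has infinite order of contact with $s=0$. So it vanishes identically.

Suppose that $F\neq0$. Fix $(t,k)\in\mathcal S$ such that the Taylor series of $F(t+v,k,\nu)$ in $(v,\nu)$
is nonzero, and let $F_0$ be its lowest homogeneous part. Letting $s\to0$, we get
\begin{equation}\label{F0}
F_0(v,y)=0,\qquad\text{where } y(v,\tau)=\tau\,n(t,k,v,0,\tau)\in V.
\end{equation}
Put $c=1/\tau+\log\tau$. For $s=0$, equation \eqref{ift} reads
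$$
y_a\log|y_a|=c\,y_a-\delta_a(v)-2\sum\nolimits_b(\re\Gamma_{ab})\,y_b+\alpha_a(e),
$$
for some analytic function $e(v,\tau)$ with values in $\ft_\R$. So the functions $\log|y_a|$ belong to the field
$\C(v,y,c,e)$, where $v$ stands for its $2h$ real coordinates.

We have $y_a/\tau\to\delta_a(v)$ as $\tau\to0$. By Lemma \ref{nonprop}, the $\log|y_a|$ are therefore linearly independent
modulo constants. Let $r$ be the rank of their differentials. By Ax's theorem, $\C(y,\log|y|)$ has
transcendence degree at least $|I|+r$. Among the coordinates $v,c$, there are $2h+1-r$ whose differentials are
independent modulo the $\dd y_a$, and these are algebraically independent over that field. So $\C(v,y,c,e)$
has transcendence degree at least $|I|+2h+1$. Hence $\C(v,y)$ has transcendence degree at least
$|I|+2h-\ell=2h+\dim V$. This contradicts \eqref{F0}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{adm}]
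By Lemma \ref{zar}, condition (A4) holds outside a proper analytic subset of $M$. By Baire's theorem, it
remains to show that a rational linear form on $\bH'$ which kills $[\lambda]$ at every point of $M$ is zero.

By Lemma \ref{exact}, such a form is a combination of the periods around the poles and discs and of the integrals
defining the $Q_a$. The latter have rational coefficients $\mu_a$ with $\sum\mu_a\alpha_a=0$. Take imaginary parts
in the resulting relation. By \eqref{Q}, the function $\sum\mu_a\im Z_a$ agrees on $M$ with a linear function of
$(k,\nu)$. By Lemma \ref{zar} this holds identically. If $\mu=0$, it follows that the given form is zero. So we
must show that $\mu=0$.

Differentiate in $\nu$ at $\nu=0$. For each $n\in V$, the holomorphic function $\sum\mu_a\Gamma_{ab}n_b$ of $t$ has
constant imaginary part, so it is independent of $t$. By analytic continuation, its real part is independent
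of $t$ on all of $\mathcal S$.

Fix $j\geq2$. Let $I_j$ be the set of indices $(\alpha,j,\pm)$, and put $\phi=\sum_{a\in I_j}\mu_a\alpha_a$.
Let $b=(\beta,j,\pm)$ and $b'=(\beta,j',+)$ with $j'\neq j$. Take $n_b=1$, $n_{b'}=-1$, and all other $n_a=0$.
Let $\epsilon_j\to0$ with the other parameters fixed. By \eqref{zeros}, the distances between the points $x_a$, $a\in I_j$, are
comparable to $\epsilon_j^{1/2}$, and $|\gamma_b|$ is comparable to $\epsilon_j^{-1/2}$. All other terms of the sum have bounded real part.
By \eqref{Gamma}, the coefficient of $\frac14\log\epsilon_j$ is
$$
\sum_{a\in I_j,\ a\neq b}\mu_a\,\alpha_a(\beta^\vee)+\mu_b\,=\,\phi(\beta^\vee)-\mu_b .
$$
It must vanish. Therefore $\phi=2\sum_{\beta\in\Delta^+}\phi(\beta^\vee)\beta$.

The operator $\phi\mapsto\sum\phi(\beta^\vee)\beta$ commutes with $W$. On each simple factor it is a scalar,
which is at least $2$, as its trace shows. Hence $\phi=0$, and $\mu_b=0$ for all $b$.
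\end{proof}

\section{Fuchsian systems with large residues}\label{s4}

In this section $(t,k,u)$ is admissible, and $A$ is given by Proposition \ref{dom}.

\subsection{Abelian local systems}

Let $P$ be the complement in $\PP$ of the poles and of the $(2h-2)(\dim G-\ell)$ branch points of $\Sigma$.
Over $P$ the centralizers of $A$ form the local system $\bt=\Sigma\times_W\ft$, and $A$ corresponds to $\lambda$.
We identify equivariant forms on $\Sigma$ with $\bt$--valued forms. The centralizers define a reduction of the trivial
bundle to $\mathcal N$. Let $\nabla^A$ be the connection on this reduction obtained from $\dd$ by orthogonal
projection for the Killing form. It is holomorphic on $P\cup D_t$.

\begin{lemma}\label{normal}
Near each branch point there are a coordinate $z$ and a root $\alpha$ with the following property. For
every equivariant $\ft$--valued form $\eta$ holomorphic on $\Sigma^\circ$, there is a holomorphic frame, on a fixed disc and depending continuously on $\eta$,
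in which
$$
A=\zeta+(e_\alpha+zf_\alpha)\,\dd z,\qquad \nabla^A+\eta=\dd+\alpha^\vee\frac{\dd z}{4z}.
$$
Here $(e_\alpha,\alpha^\vee,f_\alpha)$ is the $\mathfrak{sl}_2$--triple of $\alpha$, and $\zeta$ is holomorphic with values in $\ker\alpha$.
\end{lemma}

\begin{proof}
The discriminant has a simple zero. So just one pair of roots $\pm\alpha$ degenerates, and $A$ is regular at the
branch point. Choose $z$ with $\alpha(\lambda)^2=4z\,\dd z^2$. Regular germs with the same invariants are conjugate
\cite{Ko2}, which gives the first formula.

The connection $\dd+\alpha^\vee\dd z/4z$ preserves the centralizers, and
$\alpha^\vee$ is orthogonal to them. The trivial connection has a holomorphic matrix in the new frame. Projecting this matrix, we see
that $\nabla^A+\eta$ differs from $\dd+\alpha^\vee\dd z/4z$ by $\zeta_0+c(z)(e_\alpha+zf_\alpha)\dd z$. Here $\zeta_0$ is holomorphic
with values in $\ker\alpha$, and $c$ has at most a simple pole. The equation $(b\sqrt z)'=c\sqrt z$ has a holomorphic solution $b$.
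A change of frame by $\exp(-\int\zeta_0-b\,(e_\alpha+zf_\alpha))$ removes the difference and fixes $A$.
\end{proof}

Let $\cX$ be the set of homomorphisms $\chi:\pi_1(P)\to\mathcal N$ that lift the monodromy of $\Sigma$ and
satisfy the following condition. A loop around one branch point, whose image in $W$ is the reflection in $\alpha$,
is sent to the subgroup ${\rm SL}(2,\C)$ attached to $\alpha$. The group $\pi_1(P)$ is free on the loops around the branch points
and around all poles but one. So $\cX$ is a torsor under a torus of cocycles, with one factor $\C^*$ for each branch point and
$2h-1$ factors $T$.

The torus $T$ acts on $\cX$ by conjugation, with finite stabilizers. The quotient $\cX/T$ is a torsor under the quotient of
$\bH$ by a lattice of $2\pi i\,\bH_{\mathbb Q}$, and
\begin{equation}\label{dimX}
\dim\cX/T=(2h-2)\dim G .
\end{equation}
We write $\chi e^{-c}$ for the effect of adding a closed form of class $c\in\bH$ to a flat connection with monodromy
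$\chi$. The local monodromies of $\chi$ at the marked points of $\Sigma$ are elements of $T$. Let
$\cX^{\rm reg}$ be the open set where they are all regular. By Lemma \ref{normal}, the monodromy $\chi_A$ of $\nabla^A$ is a point of
$\cX/T$. Its local monodromies at the poles are trivial.

\subsection{Non-abelianization}

For $x\in P$ and a root $\alpha$ of $\bt_x$, call $\alpha(f(x))$ the \emph{mass} of $(x,\alpha)$, with $f$ as in (A2).
The mass is a harmonic function on a finite cover of $P$, and it is nowhere locally constant.

In the coordinate of Lemma \ref{normal}, the two roots $\pm\alpha$ have masses $\pm\frac43\re z^{3/2}$. On each of the three rays
$z^3>0$ one of them has positive mass, and this root alternates from one ray to the next. For $\chi\in\cX$, cut the flat $G$--bundle
$E_\chi$ defined by $\chi$ along the rays, and reglue it by flat sections of the root subgroups of positive mass. There is a unique
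choice of these sections for which the monodromy around the branch point becomes trivial. Indeed, an antidiagonal element of
${\rm SL}(2,\C)$ is in a unique way a product of an upper, a lower and an upper unipotent matrix. We call these three sections the
\emph{Stokes factors}.

We use a decomposition of $\PP$ into closed cells, three of which meet at each vertex. The cells are a disc $|z|\leq r_0$ around each
branch point, a disc around each pole, and small cells filling the rest. On each branch circle, three of the outgoing edges lie on the
three rays.

\begin{lemma}\label{nonab}
For a suitable decomposition, one can attach to each $\chi\in\cX^{\rm reg}$, and to each oriented edge $e$ not contained in a branch circle, a flat
automorphism $u_e(\chi)$ of $E_\chi$ along $e$, such that:
\begin{enumerate}
\item $u_e$ is a product of elements of root subgroups whose mass is positive on $e$; their coordinates, in a frame transported from the
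base point, are regular functions of $\chi$;
\item at each vertex not on a branch circle, the cyclic product of the three $u_e$ is the identity;
\item an edge leaving a branch circle carries the Stokes factor if it lies on one of the rays, and the identity otherwise.
\end{enumerate}
Reversing $e$ inverts $u_e$, and the construction commutes with conjugation by $T$.
\end{lemma}

\begin{proof}
Let $P_0$ be the complement of the open discs. If $r_0$ is small, the mass, as a function on the cover of $P_0$, has no positive local maximum above a branch circle.
For $\pm\alpha$ this holds because the mass increases outwards where it is positive. The mass of any other root is
${\rm const}+\re(cz)+O(z^{3/2})$ with $c\neq0$. Where its gradient is normal to the circle and points into the disc, it has a strict local minimum along the circle.

Put $\delta=r_0^{3/2}$. Take the polar discs so small that each mass varies by less than $\delta/8$ on their boundaries. By the maximum principle, a
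point of mass at least $w>0$ is joined to a lift of a polar circle by a path on which the mass exceeds $w-\delta/16$. Let $\mathcal G$ be the
graph formed by the edges disjoint from the branch circles. Choose the small cells so fine that paths in $P_0$ are closely followed by paths in $\mathcal G$. We then have:
\begin{enumerate}
\item[$(*)$] each vertex $(x,\alpha)$ above $\mathcal G$ of mass at least $w\geq\delta$ is joined by an edge path to a lift of a polar circle, and the
mass is at least $w-\delta/4$ on the path and on the circle.
\end{enumerate}

For $w>0$ let $U_x^w$ be the group generated by the root subgroups of mass at least $w$ at $x$. Then $[U_x^w,U_x^{w'}]\subset U_x^{w+w'}$.
Start with the values prescribed in (3), and with $u_e=1$ on $\mathcal G$. Call the cyclic product at a vertex $x$ of $\mathcal G$ its defect.
Suppose that all factors of all $u_e$ have mass at least $\delta/2$, and that every defect lies in $U_x^w$ for some $w\geq\delta$. This holds
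at the start with $w=\delta$.

The components of the defects with mass in $[w,w+\delta/4)$ form a $0$--chain on the cover of $\mathcal G$, with coefficients in the local system of root
lines. This local system has monodromy different from $1$ on each lifted polar circle, because $\chi\in\cX^{\rm reg}$. By $(*)$, the negative of the $0$--chain is
therefore the boundary of a $1$--chain supported where the mass is at least $w-\delta/4$. Its coefficients can be taken regular in $\chi$. Multiply the $u_e$ by
the corresponding root elements. These elements are central in $U_x^{\delta/2}/U_x^{w+\delta/4}$, so the new defects lie in $U_x^{w+\delta/4}$.
The mass is bounded above $P_0$, so all defects are trivial after finitely many steps.
\end{proof}

Reglue $E_\chi$ by the $u_e(\chi)$. By (2) and (3), the result extends to a $G$--local system on $\PP\setminus D_t$. Its monodromy
$$
\rho_\chi\,\in\,\Hom(\pi_1(\PP\setminus D_t),\,G)
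$$
is a regular function of $\chi\in\cX^{\rm reg}$. Its local monodromies at the poles are conjugate to those of $\chi$.

\begin{remark}\label{stable}
Conditions (2) and (3) are topological, and positivity of the mass is an open condition. So the same functions $u_e$, and the same map $\chi\mapsto\rho_\chi$, serve
for all nearby triples satisfying (A1) and (A2), after a small isotopy of the cells. By Proposition \ref{dom}(1), $A$ can be moved continuously with the triple.
\end{remark}

\subsection{Asymptotics}

Represent $\bH_0$ by a vector space of smooth closed $\bt$--valued forms $\xi$ that vanish near all the discs. The operator $\overline\partial+\xi^{0,1}$ defines a holomorphic
bundle $E_\xi$ on which $A$ is still holomorphic. For small $\xi$ this bundle is trivial. Let $A(\xi)\in H^0(\PP,L)\otimes\g$ be the expression of $A$ in the
trivialization normalized at $\infty$.

\begin{lemma}\label{fibre}
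The kernel of $\dd\cH$ on $H^0(\PP,L)\otimes\g$ at $A$ is spanned by $[\g,A]$ and the derivatives of $A(\xi)$ at $\xi=0$.
\end{lemma}

\begin{proof}
The section $A$ of $\g\otimes L$ is everywhere regular. So there is an exact sequence of vector bundles
$$
0\longrightarrow\mathfrak j\longrightarrow\g\otimes\mathcal O\xrightarrow{[\,\cdot\,,A]}\g\otimes L\xrightarrow{\ \dd\cH\ }\bigoplus L^{m_i+1}\longrightarrow0 .
$$
An element of the kernel is thus $[s,A]$, where $s:\PP\to\g$ is smooth and $\overline\partial s$ has values in $\mathfrak j$. The derivative of $A(\xi)$ in the direction $\xi$
is $[s,A]$ with $\overline\partial s=\xi^{0,1}$. So it suffices to show that the map $\bH_0\to H^1(\mathfrak j)$, $\xi\mapsto[\xi^{0,1}]$, is onto.

Near a branch point, $\mathfrak j$ is generated by $\ker\alpha$ and by $e_\alpha+zf_\alpha$, whose eigenvalues are $\pm\sqrt z$. Hence a section of
$\mathfrak j^*\otimes K_{\PP}$ is an equivariant $\ft^*$--valued holomorphic form on $\Sigma$. If it pairs to zero with every $\xi$, then it is exact by Poincar\'e duality, and so it is zero.
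The lemma follows by Serre duality.
\end{proof}

\begin{proposition}\label{wkb}
Let $\chi=\chi_Ae^{-c}\in\cX^{\rm reg}/T$, with $c\in\bH$. There are real numbers $N_n\to+\infty$ with the following property. Let $\sigma_n\to\Res c$ in $\ft^{2h}$.
For large $n$, and for $\xi$ in a fixed ball around $0\in\bH_0$, there are $A_n(\xi)\in H^0(\PP,L)\otimes\g$, holomorphic in $\xi$, such that:
\begin{enumerate}
\item the residues of $A_n(\xi)$ are conjugate to the components of $N_n\Res\lambda+\sigma_n$;
\item $A_n(\xi)/N_n\to A(\xi)$ uniformly;
\item if $\xi_n\to0$, the monodromy of $\dd+A_n(\xi_n)$ tends to $\rho_\chi$, up to conjugation.
\end{enumerate}
Moreover, $\rho_\chi$ has finite centralizer, and $\chi$ is isolated among the points $\chi'\in\cX^{\rm reg}/T$ for which $\rho_{\chi'}$ is conjugate to $\rho_\chi$.
\end{proposition}

\begin{proof}
By Hodge theory there is an equivariant form $\eta$, holomorphic on $\Sigma^\circ$ with logarithmic poles, such that $c-[\eta]$ is an imaginary class in $\bH_0$.
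By (A2), (A3) and Kronecker's theorem, there are $N_n\to+\infty$ such that $N_n[\lambda]\to c-[\eta]$ modulo the lattice acting trivially on $\cX/T$.
Choose logarithmic forms $\eta_n\to\eta$ with residues $\sigma_n$, and put
$$
\nabla_{n,\xi}=\nabla^A+\eta_n+\xi+N_nA .
$$
This is a holomorphic connection on $E_\xi$ over $P$, logarithmic at $D_t$. Its monodromy is $\chi_ne^{-\xi}$, where $\chi_n\to\chi$.

Define a logarithmic connection on $\PP$ by gluing. On the small cells and on the polar discs take $(E_\xi,\nabla_{n,\xi})$, and glue these pieces by the $u_e(\chi_ne^{-\xi})$.
On a branch disc take $\dd+N_nA$ in the frame of Lemma \ref{normal} for $\eta_n$. Apart from the term $\zeta$, which commutes with the rest, this is Airy's equation $y''=N_n^2zy$.

On each of the three rays this equation has a decaying solution. That solution is asymptotic to $z^{-1/4}\exp(\mp\frac23N_nz^{3/2})$, with the corresponding formula for its derivative, at all angles less than $\pi$ from the ray
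\cite{Wa}. In the sector between two rays we use the two corresponding solutions. They give an isomorphism from $\nabla_{n,\xi}$ to $\dd+N_nA$ which is $1+O(1/N_n)$ near the closed arc of
the branch circle in that sector. On a ray, the two isomorphisms differ by a flat section of the root subgroup of positive mass. These sections are the Stokes factors, by uniqueness of the latter.
So the three isomorphisms glue in the branch disc. The glued connection has monodromy $\rho_{\chi_ne^{-\xi}}$, and its residues are as in (1).

We claim that the $u_e$ tend to the identity. The form $A-\dd f$ is imaginary. So the parallel transport of $\nabla_{n,\xi}-N_n\dd f$ along a fixed path stays in a compact set, and so does its monodromy in $\cX^{\rm reg}$.
By Lemma \ref{nonab}(1), the factors of $u_e$ for this connection are bounded. Those for $\nabla_{n,\xi}$ are obtained by conjugating with $\exp(-N_nf)$. This multiplies the coordinate of a root $\alpha$ by
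$e^{-N_n\alpha(f)}$, which proves the claim.

So all transition functions tend to the identity on fixed neighborhoods of the edges, uniformly in $\xi$, and they are holomorphic in $\xi$. Since $H^1(\PP,\mathcal O)=0$, the implicit function theorem gives
trivializations of the glued bundles, holomorphic in $\xi$, which converge on each cell to that of $E_\xi$. Let $\dd+A_n(\xi)$ be the glued connection in this trivialization. Then (1), (2) and (3) hold.

For the last assertions, choose $\sigma_n$ so that $\chi_n$ has the same local monodromies as $\chi$. Then $\chi=\chi_ne^{-\xi_n}$ with $\xi_n\to0$. Near a pole our connections are equivalent to
$\dd+r\,\dd z/z$, where $\exp(2\pi ir)$ has centralizer $T$. Hence every isomorphism between the local systems of $\dd+A_n(\xi)$ and $\dd+A_n(\xi')$ extends over the poles, and so is constant.
By (2) and Proposition \ref{dom}(2), the residues of $A_n(\xi_n)$ generate $\g$ for large $n$. So $\rho_\chi$ has finite centralizer.

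Suppose that $\chi'$ is near $\chi$ and that $\rho_{\chi'}$ is conjugate to $\rho_\chi$. Then $\chi'=\chi e^{-\xi}$ with $\xi\in\bH_0$ small, and $A_n(\xi_n+\xi)$ is conjugate to $A_n(\xi_n)$. The group $G$ acts
properly on tuples that generate $\g$. So by (2) the conjugating elements converge along a subsequence. On each small cell we thus get isomorphisms $\varphi_n$ from $\nabla_{n,\xi_n+\xi}$ to $\nabla_{n,\xi_n}$.
They converge smoothly to a gauge transformation $\varphi$, defined on all of $P_0$, that fixes $A$. We have
$$
N_n\big(\Ad(\varphi_n)A-A\big)\,=\,(\nabla^A+\eta_n+\xi_n)-\varphi_n\cdot(\nabla^A+\eta_n+\xi_n+\xi).
$$
The right side tends to the $\bt$--valued form $\dd\log\varphi-\xi$. The limit of the left side is tangent to the adjoint orbit of $A$, so it is orthogonal to $\bt$. Hence $\xi=\dd\log\varphi$, and the periods of $\xi$
lie in $2\pi i\Lambda$. As $\xi$ is small, $\xi=0$.
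\end{proof}

\section{Monodromy map on differential systems}\label{s5}

\subsection{Smoothing the nodes}

Let $(X_0,D)$ be a nodal curve obtained from $(S_0,D_0)$ by pinching disjoint loops. Assume that the residues at the nodes of a section of $K_{X_0}(D)$ can be prescribed arbitrarily.

\begin{lemma}\label{plumb}
Let $B\in H^0(X_0,K_{X_0}(D))\otimes\g$ and $c\in\C\setminus\R$. Suppose that at each node $e$ the residues of $B$ are conjugate to $\pm r_e$, where $r_e\in c\,\ft_\R$ and $\exp(2\pi ir_e)$ is regular.
Let $\rho$ be a representation of $\pi_1(S_0\setminus D_0)$ whose restriction to each piece of the cut surface is conjugate to the monodromy of $\dd+B$ on that piece. Then $\rho$ is a limit of monodromies of
$\g$--differential systems.
\end{lemma}

\begin{proof}
Smooth the nodes by $zw=s_e$, obtaining curves $X_s$. The spaces $H^0(X_s,K_{X_s}(D))$ form a vector bundle. So each $B'$ near $B$ extends to $X_s$, holomorphically in $(B',s)$. Near the node $e$ the extension is
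$\Theta(z,w)\,\dd z/z$, with $\Theta$ holomorphic and, after a constant conjugation, close to $r_e$.

The operator $z\partial_z-w\partial_w+{\rm ad}\,r_e$ acts on $z^aw^b\g_\alpha$ by $a-b+\alpha(r_e)$, which is bounded away from zero, and on $z^aw^b\ft$ by $a-b$. Apply the implicit function theorem to absolutely convergent power series on a small
bidisc. It gives a gauge transformation, holomorphic in all variables, that turns $\Theta$ into a $\ft$--valued function $r_e(B',s)$ of the parameters alone. Rescale $z$ and $w$ so that the bidisc has radius greater than one.

The local system on $X_s$ is obtained from those on the pieces by gluing across the necks. In the above frames at $z=1$ and $w=1$, the gluing is by
$$
\exp\big(-\vartheta\,r_e(B',s)\big),\qquad\text{where } s_e=e^{\vartheta}.
$$
All choices of the logarithm $\vartheta$ occur, as the marking is changed by Dehn twists. The local systems on the pieces, with their frames, tend to those of $B$ when $(B',s)\to(B,0)$.
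The representation $\rho$ is obtained from the latter by gluing with elements $\tau_e$ of the centralizer $T$ of $\exp(2\pi ir_e)$.

For all nodes take $\vartheta=2\pi iy/c$ with $y$ real. Since $c\notin\R$, we may let $|y|\to\infty$ in such a way that $\re\vartheta\to-\infty$. The element $\exp(-\vartheta r_e)$ lies in the compact torus. So there are bounded
$x_e\in\ft$ with $\exp(-\vartheta r_e-x_e)=\tau_e$. Choose $B'\to B$ with $r_e(B',0)=r_e+x_e/\vartheta$. Since $\vartheta e^\vartheta\to0$, the gluing elements tend to $\tau_e$.
\end{proof}

\subsection{Representations of the cut surface}

Let $(g,d)$ be as in Theorem \ref{thm-i}. If $d$ is even, put $S'=S_0\setminus D_0$. If $d$ is odd, obtain $S'$ from $S_0\setminus D_0$ by removing a disc containing two of the punctures. Then $S'$ has an even number $d'$ of ends,
with $d'=0$ or $d'\geq4$. Put $h=g+d'/2\geq3$.

Cutting $S'$ along $g$ standard loops $a_1,\dots,a_g$ gives a sphere $S''$ with $2h$ ends. Label them $p_j,q_j$ so that, for $j\leq g$, the ends $p_j$ and $q_j$ are the two sides of $a_j$. If $d$ is odd, let $p_h$ be the end
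at the removed disc. Put $J=\{1,\dots,g\}$ if $d$ is even, and $J=\{1,\dots,g,h\}$ if $d$ is odd.

Let $\cR$ be the variety of pairs $(\rho,\tau)$, where $\rho\in\Hom(\pi_1(S'),G)$ and $\tau\in T^{g+d'}$ is a tuple of regular elements conjugate to the monodromies of $\rho$ along the $a_j$ and around the ends of $S'$.
Restricting $\rho$ to $S''$ maps $\cR$ onto a variety $\cR_0$. Its points are the representations of $\pi_1(S'')$ together with regular elements of $T$ conjugate to their local monodromies, those at $p_j$ and $q_j$ being inverse
to each other for $j\leq g$.

\begin{lemma}\label{irr}
The varieties $\cR$ and $\cR_0$ are irreducible, and $\dim\cR_0=(2h-1)\dim G-g\ell$.
\end{lemma}

\begin{proof}
The variety $\Hom(\pi_1(S'),G)$ is irreducible of dimension $(2h-1)\dim G$. This is clear if $d'>0$. If $d'=0$ it is a theorem of Li \cite{Li}, since $G$ is simply connected.
The variety $\cR$ is an \'etale $W^{g+d'}$--cover of an open subset of it, and the fibers of $\cR\to\cR_0$ are isomorphic to $T^g$. So it suffices to show that this cover is connected over the smooth locus.

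For one regular semisimple element, the cover $G/T\times T^{\rm reg}\to G^{\rm rs}$ is connected. If $d'=0$, restrict to the representations that are general on the $a_j$ and trivial on the dual generators. They are
smooth points, and the cover is connected over them.

Let $d'\geq4$, and let $c_1,\dots,c_{d'}$ be the monodromies around the ends. The part of the cover that does not involve $c_1$ is connected, because the remaining loops belong to a free basis. Write $c_1^{-1}=c_2C$. Fix all generators other than $c_1,c_2$, and let
$c_2$ vary in $U\tau$, where $\tau\in T$ is regular and $U$ is the maximal unipotent subgroup. This does not change the conjugacy class of $c_2$. Every element of $G$ is a product of two regular semisimple elements. So we can choose
$c_3,c_4$ such that $\tau C$ is a product of representatives of the simple reflections. Then $c_1^{-1}$ runs through a set containing Steinberg's section, which maps isomorphically to $T/W$ \cite{St}.
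Over this section the cover attached to $c_1$ is $T^{\rm reg}\to T^{\rm reg}/W$, which is connected.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $G$ be simply connected. Assume that $g\geq3$ and $d=0$, or that $g\geq1$ and $d\geq4$. Then every nonempty open subset $\mathcal U$ of $\Hom(\pi_1(S_0\setminus D_0),G)$ contains the monodromy of an irreducible
$\g$--differential system.
\end{theorem}

\begin{proof}
After shrinking $\mathcal U$, all its members are irreducible and have regular semisimple monodromy at the punctures.

\emph{Step 1: choice of the cameral curve.}
On $\cR$, write the element of $T$ attached to $p_j$ as $\exp(-2\pi i\sigma_j)$. The map $\Psi=(\im\sigma_j)_{j\in J}$ is well defined. It is a submersion at a general point, because the projection $\cR\to T^J$ is dominant.
Restriction from $S_0\setminus D_0$ to $S'$ is an open map. So there is a nonempty open set $\mathcal U'\subset\cR$, consisting of restrictions of members of $\mathcal U$, on which $\Psi$ is open and each $\im\sigma_j$ stays in one open chamber.
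Using the action of $W^{g+d'}$, we arrange that these are the chambers that define $\mathcal K$. Apply Proposition \ref{adm} to
$$
O=\{k\in\mathcal K\ :\ (k_j)_{j\in J}\in\Psi(\mathcal U')\}.
$$

Choose an admissible point of $M$, identify $S''$ with $\PP\setminus D_t$, and construct the map $\chi\mapsto\rho_\chi$. Let $\cX'\subset\cX/T$ be the locus where the local monodromies at $p_j$ and $q_j$ are inverse
to each other for $j\leq g$. It is a finite union of cosets of a subtorus, and each of them meets $\cX^{\rm reg}/T$. By \eqref{dimX} they have dimension $(2h-2)\dim G-g\ell$.

Consider the conjugates of $\rho_\chi$, together with the local monodromies of $\chi$, as $\chi$ runs through the regular points of one coset. By the last assertion of Proposition \ref{wkb}, they form a constructible subset of $\cR_0$ of dimension
$(2h-1)\dim G-g\ell$. By Lemma \ref{irr}, some dense Zariski open subset of $\cR_0$ is contained in this set for every coset. Its preimage $\mathcal U''$ in $\mathcal U'$ is open and dense. So $\Psi(\mathcal U'')$ is open and dense in $\Psi(\mathcal U')$.

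The map $k:M\to O$ is open, and admissible points are dense in $M$. We can therefore move to an arbitrarily close admissible point at which $(k_j)_{j\in J}\in\Psi(\mathcal U'')$. By Remark \ref{stable} this does not change the map $\chi\mapsto\rho_\chi$.
Let $A$ be the Higgs field at the new point, and use the coset that contains $\chi_A$. We obtain $\rho\in\mathcal U$ and $c\in\bH$ such that:
\begin{itemize}
\item $\rho|_{S''}$ is conjugate to $\rho_\chi$, where $\chi=\chi_Ae^{-c}\in\cX^{\rm reg}/T$;
\item $c$ has opposite residues at $p_j$ and $q_j$ for $j\leq g$;
\item $\Res_{p_j}c=x_j+ik_j$ with $x_j\in\ft_\R$, for $j\in J$.
\end{itemize}

\emph{Step 2: matching the residues.}
Apply Proposition \ref{wkb} with the following $\sigma_n$. At $p_j$, $j\in J$, take $x_j+i(k_j+x_j/N_n)$. At $q_j$, $j\leq g$, take the opposite value. At the other poles take the residue of $c$.
For $j\in J$, the residue of $A_n(\xi)$ at $p_j$ is then conjugate to
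\begin{equation}\label{par}
r_{n,j}=(1+i/N_n)(N_nk_j+x_j)\,\in\,(1+i/N_n)\,\ft_\R .
\end{equation}

Let $\mathcal M$ be the set of elements of $H^0(\PP,L)\otimes\g$ near $A$ whose residue at $q_j$ is conjugate to the negative of the residue at $p_j$, for $j\leq g$. Let $\mathcal Y$ be the linear space of
those for which these residues are exactly opposite.

Near a tuple of regular semisimple elements with sum zero and with no common centralizer in $\g$, the conjugacy classes can be varied independently while the sum stays zero. Indeed, a linear relation among their differentials would
give a nonzero element commuting with the whole tuple. By Proposition \ref{dom}(2), this applies to the tuple of all residues of $A$ and, if $d'>0$, to the tuple of those with $j>g$. Hence $\mathcal M$ is smooth. Moreover, every
tangent vector to $\mathcal M$ at $A$ is congruent modulo $\mathcal Y$ to one that preserves the conjugacy classes of all residues.

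The image of such a vector under $\dd\cH$ lies in $\cB_t$. Since $H^0(K)\otimes\g\subset\mathcal Y$, Proposition \ref{dom}(1) gives
$$
T_A\mathcal M=\mathcal Y+\ker\dd\cH .
$$
Also $[\g,A]\subset\mathcal Y$. So by Lemma \ref{fibre} the map $\xi\mapsto A(\xi)\in\mathcal M$ is transverse to $\mathcal Y$ at $\xi=0$. The holomorphic maps $A_n/N_n$ take values in $\mathcal M$ near $0$, and they converge to this map.
Therefore there are $\xi_n\to0$ with $A_n(\xi_n)\in\mathcal Y$.

Fix a large $n$ and put $B=A_n(\xi_n)$. After conjugation, the monodromy of $\dd+B$ is as close to $\rho|_{S''}$ as we wish. For $j\leq g$ its local monodromy at $q_j$ is regular semisimple and conjugate to the inverse of that at $p_j$. So it
extends to a representation $\rho'\in\mathcal U$.

\emph{Step 3: smoothing.}
If $d$ is even, identify $p_j$ with $q_j$ for $j\leq g$. Then $B$ is a section of $K_{X_0}(D)\otimes\g$ on the resulting nodal curve $X_0$.

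If $d$ is odd, we also attach a projective line at $p_h$. Regard the removed twice punctured disc as $\PP\setminus\{0,1,\infty\}$. Extend the local system of $\rho'$ on it to a logarithmic connection with residue $-r_{n,h}$ at $\infty$.
At $0$ choose a frame in which the connection is $\dd+r\,\dd z/z$ with $r\in\ft$. By the Birkhoff decomposition \cite[Ch.~8]{PS}, the translates $z^\mu G[[z]]\,G[z^{-1}]$, $\mu\in\Lambda$, of the big cell cover $G((z))$.
So changing the frame at $0$ by a suitable $z^\mu$ makes the bundle trivial, and the connection remains logarithmic; this is Plemelj's argument. After a constant conjugation, its residue at $\infty$ is opposite to that of $B$ at $p_h$.
Gluing these two points, we again obtain a section of $K_{X_0}(D)\otimes\g$.

In both cases the residues at the nodes can be prescribed freely, since a separating node has marked points on both sides. By \eqref{par} and Lemma \ref{plumb}, the representation $\rho'$ is a limit of monodromies of $\g$--differential systems.
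Hence $\mathcal U$ contains such a monodromy.
\end{proof}

We return to an arbitrary connected semisimple group $G$.

\begin{theorem}\label{main2}
Let $g\geq1$ and $d\geq4$. The image of the monodromy map contains an open dense subset of the character variety if $g\dim G\leq3g-3+d$. Otherwise it is dense and has measure zero.
\end{theorem}

\begin{proof}
We use two facts from \cite[Section 4]{ABDH}. First, the irreducible systems modulo conjugation form a connected orbifold whose dimension exceeds that of the character variety by $3g-3+d-g\dim G$. With Theorem \ref{thm-i}, this gives the second assertion.

Second, the kernel of the differential of the monodromy map at $(X,D,A)$ is isomorphic to the kernel of the map $H^1(X,TX(-D))\to H^1(X,\mathcal O_X)\otimes\g$ given by $A$. So the monodromy map is a submersion wherever the dual multiplication map
$$
\g^*\otimes H^0(X,K_X)\,\longrightarrow\,H^0(X,K_X^2(D))
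$$
is injective. If $g\dim G\leq3g-3+d$, this holds at some point by Lemma \ref{mult} below, and hence on an open dense set of systems. The image of that set is open, and it is dense by Theorem \ref{thm-i}.
\end{proof}

\begin{lemma}\label{mult}
Let $g\geq1$, $r\geq3$ and $rg\leq3g-3+d$. There are $(X,D)$ and $\varphi_1,\dots,\varphi_r\in H^0(X,K_X(D))$ that satisfy no nontrivial relation $\sum\beta_i\varphi_i=0$ with $\beta_i\in H^0(X,K_X)$.
\end{lemma}

\begin{proof}
We may suppose that $d=3+(r-3)g$. For $r=3$, let $X$ be the curve $y^2=F(x)$ with $\deg F=2g+2$. Let $D$ consist of one point above each root of a general cubic $c(x)$, and let $b(x)$ be the polynomial of degree at most two that equals $y$ on $D$. Put
$$
\varphi=\frac{(y+b)\,\dd x}{c\,y},\qquad\varphi_1=\frac{\dd x}{y},\qquad\varphi_2=\varphi+\frac{x^{g-1}\dd x}{y},\qquad\varphi_3=x\varphi .
$$
Identify the $\beta_i$ with polynomials in $x$ of degree less than $g$. A relation gives $\beta_2=-x\beta_3$, and then $\beta_1=x^g\beta_3$. So it is trivial.

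To pass from $r$ to $r+1$, add $g$ general points to $D$, and choose $\varphi_{r+1}$ with a pole at each of them. In a relation, $\beta_{r+1}$ vanishes at these $g$ points, so it is zero.
\end{proof}

\end{document}
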